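\documentclass[11pt,leqno]{amsart}
\usepackage[top=2.5cm,bottom=2cm,left=2.5cm,right=2cm]{geometry}
\usepackage{amssymb,bbm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\eq}{\end{equation}}
\newcommand{\TV}{\mathrm{TotVar}\,}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\bv}{\mathbf v}
\newcommand{\bn}{\mathbf n}
\newcommand{\bd}{\mathbf e}
\newcommand{\bW}{\mathbf W}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Systems of nonlocal conservation laws with general kernels]{Systems of nonlocal conservation laws with general kernels:\\ total variation bounds, stability, and singular limit}
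\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{
\rightskip .85cm
\leftskip .85cm
\parindent 0pt
\begin{footnotesize}
We establish the singular local limit for $n\times n$ systems of nonlocal conservation laws in one space dimension. We assume that the limit system is strictly hyperbolic at a constant state, that this state is strictly linearly stable for the nonlocal system, and that the transport speeds are nondegenerate. For data of small total variation we prove total variation bounds and $L^1$ stability estimates that are uniform in time and in the range of the kernel. We then show that the whole family of nonlocal solutions converges to the vanishing viscosity solution of Bianchini and Bressan. The kernel need not be convex, monotone or one-sided, and the limit system need not be genuinely nonlinear or have an entropy. The results apply to the multi-class traffic model with any number of classes, and they give convergent nonlocal approximations of every strictly hyperbolic system. We also show that linear stability, in its non-strict form, is necessary for the total variation bound.

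\medskip
\end{footnotesize}
}

\section{Introduction}
This paper deals with the Cauchy problems
\be\label{e:nlc}
\left\{
\begin{array}{l}
\partial_t u_\ee+\partial_x[F(u_\ee,\eta_\ee\ast u_\ee)]=0\\
u_\ee(0,\cdot)=u_0,
\end{array}
\right.
\qquad F(u,w):=V(w)u+g(w),\qquad \eta_\ee(x):=\frac1\ee\,\eta\Big(\frac x\ee\Big).
\eq
The unknown $u_\ee$ takes values in $\R^n$, the kernel $\eta$ takes values in the $d\times n$ matrices, and $V=\mathrm{diag}(V_1,\dots,V_n)$ and $g$ are smooth functions of $w\in\R^d$. When $g=0$, each component is transported by its own velocity, which depends on spatial averages of all the components. The formal limit of~\eqref{e:nlc} as $\ee\to0^+$ is the system
\be\label{e:cl}
\left\{
\begin{array}{l}
\partial_t u+\partial_x f(u)=0\\
u(0,\cdot)=u_0,
\end{array}
\right.
\qquad f(u):=F(u,\hat\eta(0)u),\qquad \hat\eta(\xi):=\int_\R e^{-i\xi x}\eta(x)dx.
\eq
The question whether $u_\ee$ converges to the admissible solution of~\eqref{e:cl} goes back to Zumbrun~\cite{Zum} and to Amorim, R.~Colombo and Teixeira~\cite{ACT}. By the examples in~\cite{CCS}, some structural assumption is needed.

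Most positive results concern the scalar traffic model, where $n=d=1$, $g=0$, $V'\le0$, and $\eta$ is supported in $\R_-$ and non-decreasing there. The exponential kernel was treated in~\cite{BS,CCDKP}. M.~Colombo, Crippa, Marconi and Spinolo~\cite{CCMS} covered all convex kernels by proving that the total variation of $\eta_\ee\ast u_\ee$ does not increase, and they showed that this monotonicity can fail without convexity. The total variation of $u_\ee$ itself can blow up in the presence of vacuum~\cite{CCMS21}. More recently, Coclite, De Nitti and Huang~\cite{CDH} handled piecewise constant and strictly monotone kernels by compensated compactness, and Keimer and Pflug~\cite{KP26} obtained weak$^\ast$ convergence for all monotone kernels by passing to a Hamilton--Jacobi equation.

These proofs use the maximum principle, a comparison principle, or a large family of entropies. General systems have none of them. The extension to systems is listed as an open problem in~\cite{KP23}, and the results that we know of concern special structures: scalar equations coupled through source terms~\cite{CK}, and the generalized Aw--Rascle--Zhang model with exponential kernel, where a conservation law is coupled with a transport equation~\cite{MS,ACCGK}.

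Here we treat general systems. We work with data of small total variation near a constant state $u^*$, which is the setting where~\eqref{e:cl} has a general well-posedness theory~\cite{Glimm,BB}. The kernel is allowed to jump at the origin, and we require
\be\label{e:eta}
\eta\in W^{1,1}(\R\setminus\{0\}),\qquad \int_{\R\setminus\{0\}}e^{\gamma_0|x|}\big(|\eta|+|\eta'|\big)dx<+\infty\quad\text{for some $\gamma_0>0$}.
\eq
Set $w^*:=\hat\eta(0)u^*$. In Fourier variables, the linearization at $u^*$ of the system with $\ee=1$ reads $\partial_t\hat z+i\xi A(\xi)\hat z=0$, where
\[
A(\xi):=V(w^*)+D_wF(u^*,w^*)\hat\eta(\xi).
\]
We assume strict hyperbolicity, that is
\be\label{e:hyp}
A(0)=Df(u^*)\ \text{has real eigenvalues }\lambda_1<\dots<\lambda_n.
\eq
Our main hypothesis is strict linear stability, in the form that is customary for viscous and relaxation systems~\cite{MP,SK}: there is $\theta>0$ such that
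\be\label{e:stab}
\mathrm{Re}\,\mu\le-\theta\frac{\xi^2}{1+\xi^2}\quad\text{for every $\xi\in\R$ and every eigenvalue $\mu$ of $-i\xi A(\xi)$}.
\eq
Finally, we impose a nondegeneracy condition on the transport speeds:
\be\label{e:nd}
V_i(w^*)\neq\lambda_j\ \text{ for all $i,j$},\qquad\quad V_i(w^*)=V_l(w^*)\ \text{ only if }\ V_i\equiv V_l.
\eq

\begin{theorem}\label{t:tv}
Assume~\eqref{e:eta}--\eqref{e:nd}. There are $\delta_0,C_0>0$, depending only on $F$, $\eta$ and $u^*$, with the following property. If
\be\label{e:u0}
\|u_0-u^*\|_{L^\infty}+\TV u_0\le\delta_0,
\eq
then for every $\ee>0$ the problem~\eqref{e:nlc} has a global distributional solution, which is unique among those whose $L^\infty$ norm and total variation are locally bounded in time. It satisfies
\be\label{e:tv}
\TV u_\ee(t,\cdot)\le C_0\,\TV u_0\quad\text{for every $\ee>0$ and $t\ge0$}.
\eq
If $\tilde u_\ee$ is the solution with another datum $\tilde u_0$ satisfying~\eqref{e:u0}, then
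\be\label{e:l1}
\|u_\ee(t,\cdot)-\tilde u_\ee(s,\cdot)\|_{L^1}\le C_0\big(\|u_0-\tilde u_0\|_{L^1}+|t-s|\big)\quad\text{for every $\ee>0$ and $s,t\ge0$}.
\eq
\end{theorem}

These estimates give compactness. The limit system may have no entropy, so we identify the limit by showing that its shocks satisfy Liu's admissibility condition~\cite{Liu}.

\begin{theorem}\label{t:conv}
Assume~\eqref{e:eta}--\eqref{e:u0}, with $\delta_0$ sufficiently small. As $\ee\to0^+$, the whole family $u_\ee(t,\cdot)$ converges in $L^1_{\mathrm{loc}}(\R)$, locally uniformly in $t$, to the vanishing viscosity solution of~\eqref{e:cl} constructed by Bianchini and Bressan~\cite{BB}.
\end{theorem}

We give two applications. Consider a scalar kernel that satisfies~\eqref{e:eta} and
\be\label{e:ker}
\int_\R\eta\,dx=1,\qquad \mathrm{Re}\big(i\xi\hat\eta(\xi)\big)\le-\theta'\frac{\xi^2}{1+\xi^2}\quad\text{for some $\theta'>0$ and every $\xi\in\R$}.
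\eq
Under~\eqref{e:eta}, this holds for every kernel of unit mass that is supported in $\R_-$ and non-decreasing there, convex or not (see \S\ref{s:app}). It also holds for some kernels that look both ways, such as $ae^x\mathbbm 1_{\R_-}+(1-a)e^{-x}\mathbbm 1_{\R_+}$ with $a>1/2$.

\begin{theorem}\label{t:app}
Let $\eta$ be a scalar kernel satisfying~\eqref{e:eta} and~\eqref{e:ker}. The conclusions of Theorems~\ref{t:tv} and~\ref{t:conv} hold in each of the following cases.
\begin{itemize}
\item[i)] The multi-class traffic model
\be\label{e:mc}
\partial_tu_i+\partial_x\big[u_iV_i\big(\eta_\ee\ast(u_1+\dots+u_n)\big)\big]=0,\qquad i=1,\dots,n,
\eq
near any state with $u_i^*>0$, $V_i'(w^*)<0$ and pairwise distinct speeds $V_i(w^*)$.
\item[ii)] The system
\be\label{e:any}
\partial_tu+\partial_x\big[f(\eta_\ee\ast u)+\Lambda(u-\eta_\ee\ast u)\big]=0,
\eq
where $f$ is any smooth flux satisfying~\eqref{e:hyp} and $\Lambda>\lambda_n$ is a constant.
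\end{itemize}
\end{theorem}

The model~\eqref{e:mc} is the one of Chiarello and Goatin~\cite{CG} with a common kernel, and its local counterpart is studied in~\cite{BGC}. For $n=1$, item i) shows that small data away from vacuum obey a uniform total variation bound without the convexity assumption of~\cite{CCMS}.

Our last result says that, for the bound~\eqref{e:tv}, condition~\eqref{e:stab} is optimal up to the borderline cases.

\begin{theorem}\label{t:nec}
Assume~\eqref{e:eta}. Suppose that, for some $\delta_0,C_0>0$, every smooth datum satisfying~\eqref{e:u0} has a global solution satisfying~\eqref{e:tv}. Then, for every $\xi\in\R$, all eigenvalues of $-i\xi A(\xi)$ have non-positive real part.
\end{theorem}

Among the borderline cases that we do not cover are vacuum states and the kernel $\mathbbm 1_{]-1,0[}$. We do not obtain a convergence rate.

The closest precedents of Theorem~\ref{t:tv} are the estimates of Bianchini and Bressan~\cite{BB} for the identity viscosity matrix, and those of Bianchini for the semidiscrete upwind scheme~\cite{Bia03} and the Jin--Xin relaxation~\cite{Bia06}. The last two are related to~\eqref{e:any} with the constant and the exponential kernel, respectively. These works decompose $\partial_xu$ along a center manifold of travelling waves, and the resulting scalar components solve equations that obey a maximum principle. In all three the effective viscosity matrix commutes with $Df$. This fails for~\eqref{e:mc} when $n\ge2$, and under~\eqref{e:stab} there need be no maximum principle even when $n=1$.

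We use a different decomposition. Let $\cA$ be the derivative of the nonlocal flux at the solution $u$, so that $\partial_tu=-\cA\,\partial_xu$. Then $u$ is a travelling wave of speed $s$ exactly when $\partial_xu$ is an eigenfunction of $\cA$ with eigenvalue $s$. We therefore split $\partial_xu$ by means of approximate spectral projections of $\cA$. To the $j$-th piece we attach the whole sequence of its images under the powers of $\cA-\lambda_j$, and we show that the $\ell^2$ norm of this sequence is a subsolution of a continuity equation. This replaces the maximum principle. A commutator identity bounds all the errors by one quadratic quantity, which vanishes on travelling waves. To estimate it we use functionals modelled on Glimm's interaction potential~\cite{Glimm} and on the length and area functionals of~\cite{BB}. The derivation of~\eqref{e:l1} from a bound on the linearized equation also follows~\cite{BB}.

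\subsection*{Paper outline}
In \S\ref{s:p} we study the linearized equation and recall a uniqueness theorem for~\eqref{e:cl}. Theorems~\ref{t:tv},~\ref{t:conv},~\ref{t:app} and~\ref{t:nec} are proved in \S\ref{s:tv}, \S\ref{s:conv}, \S\ref{s:app} and \S\ref{s:nec}.

\subsection*{Notation}
\begin{itemize}
\item $r_j$, $\ell_j$: right and left eigenvectors of $A(0)$ for $\lambda_j$, with $\ell_jr_j=1$.
\item $|\cdot|$: the sum of the moduli of the entries on $\R^n$ and $\R^n\otimes\R^n$, the induced norm for matrices acting on $\R^n$, and the Hilbert norm on $\ell^2$ and $\ell^2\otimes\ell^2$.
\item $\|K\|_\gamma$: the supremum over $x_0\in\R$ of the norm of the operator $K$ on $L^1(\R,e^{-\gamma|x-x_0|}dx)$.
\item $\tn\Psi:=\iint_{\R^2}e^{-\gamma|x-x'|}|\Psi(x,x')|dxdx'$. An operator $K$ acting on one of the two variables has norm at most $\|K\|_\gamma$ with respect to $\tn\cdot$.
\item $\vartheta$: a fixed function in $C^\infty_c(\R)$ with unit integral.
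\item $C$, $O(\cdot)$: constants and bounds that depend only on $F$, $\eta$, $u^*$ and on parameters already fixed. They never depend on the solution, or on $\delta$ and $t^*$ in~\eqref{e:boot}.
\end{itemize}

\section{Preliminary results}\label{s:p}
The estimates~\eqref{e:tv} and~\eqref{e:l1} are invariant under the rescaling $(t,x)\mapsto(\ee t,\ee x)$. In this section and in the next we thus take $\ee=1$, drop the index, and write $w:=\eta\ast u$.

\subsection{The linearized equation}\label{ss:lin}
We call a function of $(t,x)$ \emph{regular} if it is smooth and it is continuous in time with values in $L^1(\R)$, together with all its derivatives. Set $H:=D_wF(u,w)$ and $H^*:=D_wF(u^*,w^*)$, and let $D\eta$ be the distributional derivative of $\eta$, which is a finite measure. The system can be written as
\[
\partial_tu+V(w)\partial_xu=-H\,(D\eta\ast u).
\]
This is a diagonal transport system in which $\partial_x[V(w)]$ and the right-hand side involve no derivatives of $u$. The usual iteration along characteristics applies, see for instance~\cite{KP17}. If $u_0$ is smooth and its derivatives of all positive orders are integrable, there is a local solution with $\partial_xu$ and $\partial_tu$ regular. It depends smoothly on parameters in the datum, and it can be continued as long as its $L^\infty$ norm and total variation stay bounded. Until \S\ref{ss:end} we consider such a solution on an interval $[0,t^*]$, and we assume
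\be\label{e:boot}
\|u(t,\cdot)-u^*\|_{L^\infty}+\|\partial_xu(t,\cdot)\|_{L^1}\le\delta\le1\quad\text{for every $t\in[0,t^*]$}.
\eq
By~\eqref{e:eta} we have $|\eta(x)|\le Ce^{-\gamma_0|x|}$. Hence $|w-w^*|+|\partial_xw|\le C\delta$ and $\|\partial_xH\|_{L^1}\le C\delta$. We define
\[
\cA z:=V(w)z+H\,\eta\ast z,\qquad \cP z:=\partial_tz+\partial_x(\cA z),\qquad p:=\partial_xu,\qquad q:=\partial_tu.
\]
The equation and its derivatives give
\be\label{e:pq}
q=-\cA p,\qquad \cP p=\cP q=0.
\eq
Let $S(t,s)$ be the solution operator of $\cP z=0$. We write $\cA^*$ and $S^*(t-s)$ for the operators $\cA$ and $S(t,s)$ that correspond to $u\equiv u^*$. To a function $z$ we associate the function of two space variables
\be\label{e:Psi}
\Psi[z](t,x,x'):=q(t,x)\otimes z(t,x')+p(t,x)\otimes(\cA z)(t,x').
\eq
Note that $\Psi[p]=q\otimes p-p\otimes q$ vanishes if $u$ is a travelling wave.

\begin{lemma}\label{l:comm}
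Let $0\le\gamma\le\gamma_0$. Then
\be\label{e:basic}
\|\cA-\cA^*\|_\gamma\le C\delta,\qquad \|S(t,s)\|_\gamma\le e^{C(t-s)}.
\eq
There is a time dependent linear operator $\cB$, with $\|\cB\Psi\|_{L^1}\le C\tn\Psi$, such that every regular $z$ satisfies
\be\label{e:comm}
\cP\cA z-\cA\cP z=\cB\Psi[z].
\eq
Consequently, for every polynomial $P$ and at every time,
\be\label{e:commP}
\Psi[P(\cA)z]=(I\otimes P(\cA))\Psi[z],\qquad \|\cP P(\cA)z-P(\cA)\cP z\|_{L^1}\le C_P\tn{\Psi[z]}.
\eq
\end{lemma}
\begin{proof}
The first inequality in~\eqref{e:basic} is clear. Set $\nu:=-H^*D\eta$. Then
\be\label{e:split}
\cP z=\partial_tz+\partial_x(V(w)z)-\nu\ast z+\mathcal Kz,\qquad \mathcal Kz:=(H-H^*)D\eta\ast z+(\partial_xH)\,\eta\ast z.
\eq
The $L^1$ bound on $\partial_xH$ and the pointwise bound on $\eta$ give $\|\mathcal K\|_\gamma\le C\delta$. The bound on $S$ follows from Gr\"onwall's lemma.

The left-hand side of~\eqref{e:comm} equals $(\partial_t\cA)z+(\partial_x\cA)\cA z$, where the derivatives act on the coefficients of $\cA$. This is $\cB(q\otimes z)+\cB(p\otimes\cA z)$, provided
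\[
\cB(y\otimes z):=D^2F(u,w)\big[(y,\eta\ast y),(z,\eta\ast z)\big].
\]
Since $D^2_{uu}F=0$, every term contains a convolution. Thus $\cB$ acts on functions of two variables, and
\[
|\cB\Psi(x)|\le C\int_\R|\eta(x-x')|\big(|\Psi(x,x')|+|\Psi(x',x)|\big)dx'+C\iint_{\R^2}|\eta(x-x')||\eta(x-x'')||\Psi(x',x'')|dx'dx''.
\]
Integrating in $x$ we get $\|\cB\Psi\|_{L^1}\le C\tn\Psi$. The identity in~\eqref{e:commP} follows from~\eqref{e:Psi}. The inequality follows from this identity and~\eqref{e:comm}, by induction on the degree.
\end{proof}

\subsection{A consequence of linear stability}
Set
\[
Q(\zeta):=\prod_{j=1}^n(\zeta-\lambda_j)^{8n}.
\]
The next lemma expresses the fact that, after a long time, solutions of the linearized equation only see the part of the spectrum of $\cA$ that is close to $\lambda_1,\dots,\lambda_n$.

\begin{lemma}\label{l:decay}
For every $\kappa>0$ there are $T\ge1$ and $\gamma\in\,]0,\gamma_0]$ such that, if $\delta$ is small enough,
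\be\label{e:decay}
\big(1+\|S(t,t-T)\|_\gamma\big)\,\|Q(\cA(t))S(t,t-T)\|_\gamma\le\kappa/2\quad\text{for every $t\in[T,t^*]$}.
\eq
\end{lemma}
\begin{proof}
By~\eqref{e:eta}, $\nu$ is the sum of a function $\nu_a\in L^1$ and a Dirac mass at the origin with a matrix coefficient $J$. Let $J_0$ be obtained from $J$ by setting to zero the entries $(i,l)$ with $V_i(w^*)\ne V_l(w^*)$.

{\sc Step 1:} we show that, for fixed $T$,
\be\label{e:close}
\|S(t,t-T)-S^*(T)\|_0\le2|e^{TJ_0}|+o(1)\quad\text{as $\delta\to0$, uniformly in $t$ and $u$}.
\eq
Dropping $\mathcal K$ from~\eqref{e:split} changes $S(t,t-T)$ by $O(\delta)$. We expand the remaining solution operator by iterating Duhamel's formula in the term $\nu\ast z$, and we apply it to a Dirac mass in the component $i_0$. The result is a superposition of Dirac masses located at the end points $X$ of broken paths. A path follows the characteristics of $V_{i_0}(w),V_{i_1}(w),\dots,V_{i_m}(w)$ in turn. It switches at times $s_1<\dots<s_m$ and jumps by $y_l$ at time $s_l$. Its weight is $\prod_l\nu_{i_li_{l-1}}(dy_l)\,ds_l$. The weights do not depend on $u$, and their total mass is at most $e^{CT}$.

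Consider first the paths that only use the atom $J_0$. By~\eqref{e:nd}, each of them follows a single characteristic. Their total contribution is a transport operator multiplied by $e^{TJ_0}$, and it has norm at most $|e^{TJ_0}|$.

Every other path has a jump $y_l$ distributed according to $\nu_a$, or a time $s_l$ at which it switches, without jumping, between two different speeds. We single out one such variable and freeze the others. Its weight is an integrable function $\varphi$. When $u\equiv u^*$, the end point $X^*$ is a non-constant affine function of this variable. Since $|w-w^*|+|\partial_xw|\le C\delta$, the function $X-X^*$ and its derivative are $O(\delta)$. Hence the push-forwards of $\varphi$ by $X$ and by $X^*$ are integrable functions whose $L^1$ distance is $o(1)$, as one sees by approximating $\varphi$ with continuous functions of compact support. The bound is uniform in $u$ and in the starting point. Dominated convergence in the frozen variables gives~\eqref{e:close}.

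The same description shows that the symbol $e^{-i\xi TA(\xi)}$ of $S^*(T)$ is the sum of $e^{-i\xi TV(w^*)}e^{TJ_0}$ and the Fourier transform of a function $k_T\in L^1$.

{\sc Step 2:} we estimate $S^*$ at high frequencies. We let $\xi\to\infty$ in the above decomposition with $T=1$. By~\eqref{e:stab} and the Riemann--Lebesgue lemma, the spectral radius of $e^{J_0}$ is less than $1$. So $|e^{TJ_0}|$ decays exponentially. Fix $T_0$ with $|e^{T_0J_0}|\le1/8$, and then a Fej\'er kernel $\mathfrak f$ such that convolution with $k_{T_0}-\mathfrak f\ast k_{T_0}$ has norm at most $1/4$. Then $\|S^*(T_0)-\mathfrak f\ast S^*(T_0)\|_0\le1/2$. Let $\psi\in C_c^\infty(\R)$ be equal to $1$ on the support of $\hat{\mathfrak f}$, and let $\psi(D)$ be the corresponding Fourier multiplier. Since
\[
(I-\psi(D))S^*(mT_0)=(I-\psi(D))\big(S^*(T_0)-\mathfrak f\ast S^*(T_0)\big)^m,
\]
the norm $\|(I-\psi(D))S^*(T)\|_0$ decays exponentially in $T$.

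{\sc Step 3:} we estimate $S^*$ at bounded frequencies. By~\eqref{e:stab} and Schur's triangular form, there is $c>0$ such that $|e^{-i\xi TA(\xi)}|\le C(1+T)^{n-1}e^{-c\xi^2T}$ on the support of $\psi$. By Duhamel's formula, the $\xi$-derivative of this symbol is bounded there by $C(1+T)^{2n-1}e^{-c\xi^2T}$. By the Cayley--Hamilton theorem, $Q(A(\xi))$ vanishes to order $8n$ at $\xi=0$. Using $\|k\|_{L^1}\le C\|\hat k\|_{H^1}$ and {\sc Step 2}, we obtain
\[
\|S^*(T)\|_0\le CT^{2n-1},\qquad \|Q(\cA^*)S^*(T)\|_0\le CT^{2n-1-(8n-1)/2}\le CT^{-2n}\qquad\text{for $T\ge1$},
\]
with $C$ independent of $T$.

{\sc Step 4:} we take $T$ large and then $\delta$ small. By~\eqref{e:basic},~\eqref{e:close} and {\sc Step 3}, the two norms in~\eqref{e:decay} with $\gamma=0$ are at most $CT^{2n-1}$ and $CT^{-2n}$. For any operator $K$, averaging in $x_0$ and interpolation of weighted $L^1$ spaces give
\[
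\|K\|_0\le\|K\|_\gamma\le\|K\|_0^{1-\gamma/\gamma_0}\|K\|_{\gamma_0}^{\gamma/\gamma_0}.
\]
In view of~\eqref{e:basic}, this yields~\eqref{e:decay} for a small $\gamma>0$ that depends on $T$ and not on $\delta$.
\end{proof}

\subsection{Inversion of $\cA-\lambda_j$}
We now show that a function $z$ can be recovered from $(\cA-\lambda_j)z$ and one scalar. We fix $j$ and set
\[
\mu_x(z):=\ell_j(\vartheta\ast z)(x),\qquad \mu_x'(z):=\ell_j(\vartheta'\ast z)(x),\qquad B:=H^*\int_\R x\,\eta(x)dx,\qquad b_j:=\ell_jBr_j.
\]
Since $A'(0)=-iB$, the matrix $-i\xi A(\xi)$ has an eigenvalue $-i\xi\lambda_j-b_j\xi^2+O(\xi^3)$. Hence $b_j>0$ by~\eqref{e:stab}.

\begin{lemma}\label{l:inv}
There are $\gamma_1\in\,]0,\gamma_0]$ and $K\ge1$ with the following property. Let $x\in\R$ and $\cX_x:=L^1(\R,e^{-\gamma_1|y-x|}dy;\R^n)$. Let $\cA'$ be an operator such that $\alpha:=\|\cA'-\cA^*\|_{\gamma_1}$ is small enough. Then there are $\phi\in\cX_x$ and a linear operator $R$ on $\cX_x$, both of norm at most $K$, such that
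\be\label{e:inv}
z=\mu_x(z)\,\phi+R(\cA'-\lambda_j)z\quad\text{for every $z\in\cX_x$}.
\eq
They differ in norm by $O(\alpha)$ from the pair $\phi^*=r_j$, $R^*$ that corresponds to $\cA'=\cA^*$. The numbers $c_m^*:=\mu_x'((R^*)^mr_j)$ do not depend on $x$, and
\be\label{e:cstar}
c_0^*=0,\qquad c_1^*=-1/b_j.
\eq
\end{lemma}
\begin{proof}
By translation we can take $x=0$. Let $\pi:=r_j\ell_j$ be the eigenprojection, and set
\[
Y(\xi):=A(\xi)-\lambda_j+\frac{A(\xi)-A(0)}{i\xi}\,\pi,\qquad\text{so that}\qquad A(\xi)-\lambda_j=Y(\xi)\Big(I-\frac{\pi}{1+i\xi}\Big).
\]
The symbol $Y$ is a constant matrix plus the Fourier transform of an exponentially decaying function. For real $\xi\ne0$ it is invertible, because by~\eqref{e:stab} the matrix $A(\xi)$ has no real eigenvalue. The matrix $Y(0)=A(0)-\lambda_j-B\pi$ is invertible because $b_j\ne0$, and $Y(\infty)=V(w^*)-\lambda_j$ is invertible by~\eqref{e:nd}. Thus $\det Y$ is bounded away from zero on a strip $|\mathrm{Im}\,\xi|\le\gamma_1$, with $0<\gamma_1<\min\{1,\gamma_0\}$. By Wiener's lemma for exponential weights~\cite{GLS}, $Y^{-1}$ is a constant plus the Fourier transform of a function in $L^1(e^{\gamma_1|y|}dy)$. So $Y(D)^{-1}$ is bounded on $\cX_0$.

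Given $z\in\cX_0$, let $h:=(\cA^*-\lambda_j)z$ and $v:=(e^{-y}\mathbbm 1_{\R_+})\ast\ell_jz$. The factorization gives $z-vr_j=Y(D)^{-1}h$, and hence $v'=\ell_jz-v=\ell_jY(D)^{-1}h$. Therefore
\[
z=v(0)r_j+R_1h,\qquad R_1h(y):=Y(D)^{-1}h(y)+r_j\int_0^y\ell_jY(D)^{-1}h.
\]
By Fubini's theorem $R_1$ is bounded on $\cX_0$. We apply $\mu_0$ to eliminate $v(0)$. This gives~\eqref{e:inv} for $\cA^*$, with $\phi^*=r_j$ and $R^*h:=R_1h-\mu_0(R_1h)r_j$. In the general case we take
\[
\phi:=\big(I+R^*(\cA'-\cA^*)\big)^{-1}r_j,\qquad R:=\big(I+R^*(\cA'-\cA^*)\big)^{-1}R^*.
\]

Clearly $c_0^*=0$. Since $\ell_j(r_j-Br_j/b_j)=0$, there is a vector $z_1$ with $(A(0)-\lambda_j)z_1=r_j-Br_j/b_j$. The function $z(y):=z_1-yr_j/b_j$ satisfies $(\cA^*-\lambda_j)z=r_j$. Applying $\mu_0'$ to~\eqref{e:inv} we find $c_1^*=\mu_0'(z)=-1/b_j$.
\end{proof}

\subsection{The limit system}
A point $(\bar t,\bar x)$ with $\bar t>0$ is a point of approximate jump of a function $u$ if there are $u^-\ne u^+$ and $s\in\R$ such that $u(\bar t+\varrho t,\bar x+\varrho x)$ converges in $L^1_{\mathrm{loc}}(\R^2)$, as $\varrho\to0^+$, to
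\be\label{e:U}
U(t,x):=u^-\mathbbm 1_{\{x<st\}}+u^+\mathbbm 1_{\{x>st\}}.
\eq
If $u$ is a distributional solution of~\eqref{e:cl} with values near $u^*$, then $u^+$ lies on one of the $n$ Hugoniot curves through $u^-$. Each state $u^\sharp$ of this curve has a speed $s^\sharp$, with $f(u^\sharp)-f(u^-)=s^\sharp(u^\sharp-u^-)$. \emph{Liu's condition} requires that $s\le s^\sharp$ for every $u^\sharp$ between $u^-$ and $u^+$.

\begin{theorem}[Bianchini--Bressan~\cite{BB}, Bressan--De Lellis~\cite{BDL}]\label{t:known}
Let $f$ be smooth and satisfy~\eqref{e:hyp}. There is $\delta_1>0$ such that the following holds.
\begin{itemize}
\item[i)] If $\|u_0-u^*\|_{L^\infty}+\TV u_0\le\delta_1$, the solutions of $\partial_tu+\partial_xf(u)=\ee\partial_{xx}u$ with datum $u_0$ converge as $\ee\to0^+$. The limit, called the vanishing viscosity solution, depends on $u_0$ with finite speed of propagation.
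\item[ii)] Let $u$ be a distributional solution of~\eqref{e:cl} with $u-u^*\in C^0(\R_+,L^1(\R))$ and $\TV u(t,\cdot)\le\delta_1$ for every $t$. If Liu's condition holds at every point of approximate jump, then $u$ is the vanishing viscosity solution.
\end{itemize}
\end{theorem}

\section{Proof of Theorem~\ref{t:tv}}\label{s:tv}
Let $z$ be a regular solution of $\cP z=0$ on $[0,t^*]$. Our goal is the bound $\|z(t)\|_{L^1}\le C\|z(0)\|_{L^1}$. The choice $z=p$ will give~\eqref{e:tv}, and the general case will give~\eqref{e:l1}.

\subsection{Choice of the parameters}
For each $j$ and each $(t,x)$ we apply Lemma~\ref{l:inv} with $\cA'=\cA(t)$, and we set
\[
c_m:=\mu_x'(R^m\phi),\qquad c(\zeta):=\sum_{m\ge0}c_m\zeta^m,\qquad c^*(\zeta):=\sum_{m\ge0}c_m^*\zeta^m.
\]
We do not display the dependence of $\phi$, $R$ and $c$ on $(j,t,x)$. Note that they do not depend on $z$. We have $|c_m|\le CK^m$ and $|c_m-c_m^*|\le C(m+1)K^m\delta$. By~\eqref{e:cstar} we can fix $\rho>0$ such that $K\rho\le1/2$, $4\rho\le\min_{i\ne j}|\lambda_i-\lambda_j|$ and, for $\delta$ small,
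\be\label{e:rho}
c_1+\sum_{m\ge2}m|c_m|\rho^{m-1}\le-\frac1{2b_j},\qquad \frac{c^*(\sigma)}{\sigma}\le-\frac1{2b_j},\qquad |c(\sigma)-c^*(\sigma)|\le C\delta\qquad\text{for $\sigma\in[-\rho,\rho]$}.
\eq
Let $\Gamma_j$ be the circle $|\zeta-\lambda_j|=\rho/2$. We define $4\kappa$ as the minimum of $|Q|$ on $\Gamma_1\cup\dots\cup\Gamma_n$, and we fix $T$ and $\gamma$ by Lemma~\ref{l:decay}. From now on only $\delta$ will be reduced. We set
\be\label{e:E}
\cI[z]:=\int_0^{t^*}\tn{\Psi[z](t)}\,dt,\qquad E[z]:=\|z(0)\|_{L^1}+\cI[z].
\eq
Integrals with no specified domain are taken over $[0,t^*]$ in time and over $\R$ in each space variable.

\subsection{Wave decomposition}
Fix a smooth $\chi:\R_+\to[0,1]$ that vanishes near $0$ and equals $1$ on $[1,+\infty[$. In the next statement $y_0^j$ is the part of $z$ in the $j$-th family, and $y_k^j$ stands for $(\cA-\lambda_j)^ky_0^j$.

\begin{proposition}\label{p:dec}
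If $\delta$ is small enough, there are regular functions $y_k^j$, for $j=1,\dots,n$ and $k\ge0$, with the following properties. They vanish at $t=0$, only finitely many of them are not identically zero, and
\be\label{e:dec1}
\sum_{j=1}^ny_0^j=\chi z,\qquad \sup_t\|y_k^j(t)\|_{L^1}\le C\Big(\frac\rho2\Big)^k\sup_t\|z(t)\|_{L^1}.
\eq
Moreover, with $h_k^j:=(\cA-\lambda_j)y_k^j-y_{k+1}^j$,
\be\label{e:dec2}
\iint\big(|\cP y_k^j|+|h_k^j|\big)dxdt\le C\Big(\frac\rho2\Big)^kE[z].
\eq
\end{proposition}
\begin{proof}
For a regular $y$ that vanishes near $t=0$, set $Gy(t):=S(t,t-T)y(t-T)$ if $t\ge T$, and $Gy(t):=0$ otherwise. Duhamel's formula gives
\be\label{e:G}
\cP Gy=G\cP y,\qquad y(t)-Gy(t)=\int_{\max\{t-T,0\}}^tS(t,s)\cP y(s)ds.
\eq

{\sc Step 1:} we show that
\be\label{e:IG}
\cI[Gy]\le C\,\cI[y],\qquad \cI[Q(\cA)Gy]\le\kappa\,\cI[y].
\eq
Fix $t\ge T$, let $s:=t-T$, and set $\bar y(\tau):=S(\tau,s)y(s)$ for $\tau\in[s,t]$. By~\eqref{e:comm} we have $\cP\cA\bar y=\cB\Psi[\bar y]$. Since $p$, $q$ and $\bar y$ solve the linearized equation, it follows that
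\[
\Psi[\bar y](\tau)=\big(S(\tau,s)\otimes S(\tau,s)\big)\Psi[y](s)+p(\tau)\otimes\int_s^\tau S(\tau,\tau')\cB\Psi[\bar y](\tau')d\tau'.
\]
Gr\"onwall's lemma gives $\tn{\Psi[\bar y](\tau)}\le C\tn{\Psi[y](s)}$. By~\eqref{e:boot}, the last term then has norm at most $C\delta\tn{\Psi[y](s)}$. We take $\tau=t$, apply $I\otimes Q(\cA(t))$ and use~\eqref{e:commP} and~\eqref{e:decay}. The result is
\[
\tn{\Psi[Q(\cA)Gy](t)}\le(\kappa/2+C\delta)\tn{\Psi[y](t-T)}.
\]
For small $\delta$, integration in $t$ gives~\eqref{e:IG}.

{\sc Step 2:} we define $z_0:=\chi z$ and $z_{m+1}:=Q(\cA)Gz_m$. Then $z_m\equiv0$ if $mT>t^*$. By~\eqref{e:decay} and~\eqref{e:IG},
\be\label{e:zm1}
\sup_t\|z_m(t)\|_{L^1}\le\kappa^m\sup_t\|z(t)\|_{L^1},\qquad \cI[z_m]\le\kappa^m\cI[z].
\eq
By~\eqref{e:commP},~\eqref{e:decay},~\eqref{e:G} and~\eqref{e:IG},
\[
\iint|\cP z_{m+1}|\le C\cI[Gz_m]+\iint|Q(\cA)G\cP z_m|\le C\kappa^m\cI[z]+\kappa\iint|\cP z_m|.
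\]
Also, $\iint|\cP z_0|=\iint|\chi'z|\le C\|z(0)\|_{L^1}$ by~\eqref{e:basic}. We solve this recursion, and we estimate $z_{m+1}-Q(\cA)z_m=Q(\cA)(Gz_m-z_m)$ by the second identity in~\eqref{e:G}. We obtain
\be\label{e:zm2}
\iint\big(|\cP z_m|+|z_{m+1}-Q(\cA)z_m|\big)dxdt\le C(2\kappa)^mE[z].
\eq

{\sc Step 3:} we build a substitute for $(\zeta-\cA)^{-1}z_0$. With the polynomial $Q(\zeta,\zeta'):=\frac{Q(\zeta)-Q(\zeta')}{\zeta-\zeta'}$, we set
\[
\mathbf y(\zeta):=\sum_{m\ge0}\frac{Q(\zeta,\cA)z_m}{Q(\zeta)^{m+1}},\qquad y_k^j:=\frac1{2\pi i}\oint_{\Gamma_j}(\zeta-\lambda_j)^k\,\mathbf y(\zeta)d\zeta.
\]
The sum is finite, so $\mathbf y$ is a real rational function of $\zeta$ with poles only at $\lambda_1,\dots,\lambda_n$. Hence the $y_k^j$ are real and vanish for large $k$. Since $\zeta\mathbf y(\zeta)\to z_0$ as $\zeta\to\infty$, the residues $y_0^j$ add up to $z_0$. We have $|Q|\ge4\kappa$ on $\Gamma_j$. So~\eqref{e:zm1} gives the inequality in~\eqref{e:dec1}, while~\eqref{e:commP},~\eqref{e:zm1} and~\eqref{e:zm2} give the bound on $\cP y_k^j$. Finally,
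\[
(\zeta-\cA)\mathbf y(\zeta)=\sum_{m\ge0}\frac{(Q(\zeta)-Q(\cA))z_m}{Q(\zeta)^{m+1}}=z_0+\sum_{m\ge0}\frac{z_{m+1}-Q(\cA)z_m}{Q(\zeta)^{m+1}}.
\]
We multiply by $(\zeta-\lambda_j)^k/(2\pi i)$ and integrate on $\Gamma_j$. The left-hand side gives $-h_k^j$ and the term $z_0$ gives zero. The bound on $h_k^j$ now follows from~\eqref{e:zm2}.
\end{proof}

\subsection{The dissipation inequality}\label{ss:diss}
We define
\[
v_k^j(t,x):=\mu_x\big(y_k^j(t)\big),\qquad \bv^j:=\big(\rho^{-k}v_k^j\big)_{k\ge0}\in\ell^2,\qquad \Xi(a_0,a_1,\dots):=\rho\,(a_1,a_2,\dots).
\]
The operator $\Xi$ has norm $\rho$, and $\Xi\bv^j=(\rho^{-k}v^j_{k+1})_{k\ge0}$. We omit $j$ when it is fixed. The errors will be measured by
\be\label{e:cE}
\cE(t,x):=\sum_{j,k}\rho^{-k}\big(\|\cP y_k^j(t)\|_{\cX_x}+\|h_k^j(t)\|_{\cX_x}\big),\qquad \iint\cE\,dxdt\stackrel{\eqref{e:dec2}}{\le}CE[z].
\eq
By the definition of $h_k$, we have $\partial_tv_k+\partial_x(\lambda_jv_k+v_{k+1})=\mu_x(\cP y_k)-\mu_x'(h_k)$. Hence
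\be\label{e:vt}
\partial_t\bv+\partial_x\big[(\lambda_j+\Xi)\bv\big]=O(\cE).
\eq
By~\eqref{e:inv}, $y_k=v_k(t,x)\phi+R(y_{k+1}+h_k)$ in $\cX_x$. We iterate this identity and get
\be\label{e:rep}
y_k=\sum_{m\ge0}v_{k+m}(t,x)R^m\phi+\sum_{m\ge0}R^{m+1}h_{k+m},\qquad \sum_{k\ge0}\rho^{-k}\Big\|\sum_{m\ge0}R^{m+1}h_{k+m}\Big\|_{\cX_x}\le2K\cE(t,x),
\eq
where the inequality uses $K\rho\le1/2$. Applying $\mu_x'$ to~\eqref{e:rep} we arrive at
\be\label{e:vx}
\partial_x\bv=c(\Xi)\bv+O(\cE).
\eq
The two equations~\eqref{e:vt} and~\eqref{e:vx} are local in $(t,x)$. Where $\bv\ne0$ we set
\[
N:=|\bv|,\qquad \bn:=\bv/N,\qquad \sigma:=\bn\cdot\Xi\bn\in[-\rho,\rho],\qquad \bd:=(\Xi-\sigma)\bn.
\]
Thus $\bd\perp\bn$ and $|\bd|\le\rho$. One can think of $N$ as the density of $j$-waves and of $\lambda_j+\sigma$ as their speed.

The function $\bv$ is smooth and takes values in a finite dimensional space. For smooth $\beta$, the quantity $\beta(\sigma)N$ is a positively $1$-homogeneous function of $\bv$, smooth away from the origin, and Lipschitz continuous with a constant independent of the dimension. So we can use the chain rule where $\bv\ne0$, while the derivatives of $\beta(\sigma)N$ vanish a.e.\ where $\bv=0$.

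\begin{lemma}\label{l:diss}
We have
\be\label{e:diss}
-CN|\bd|^2-C\cE\le\partial_tN+\partial_x\big[(\lambda_j+\sigma)N\big]\le-\frac1{2b_j}N|\bd|^2+C\cE.
\eq
Consequently,
\be\label{e:N}
\sup_t\int N\,dx+\iint N|\bd|^2dxdt\le CE[z],\qquad \sup_t\|z(t)\|_{L^1}\le CE[z].
\eq
\end{lemma}
\begin{proof}
We have $(\lambda_j+\sigma)N=\bn\cdot(\lambda_j+\Xi)\bv$, and $N\partial_x\bn$ is the component of $\partial_x\bv$ orthogonal to $\bn$. Therefore~\eqref{e:vt} and~\eqref{e:vx} give
\[
\partial_tN+\partial_x\big[(\lambda_j+\sigma)N\big]=\partial_x\bn\cdot(\lambda_j+\Xi)\bv+O(\cE)=\partial_x\bv\cdot\bd+O(\cE)=N\,c(\Xi)\bn\cdot\bd+O(\cE).
\]
Dividing $c(\Xi)-c(\sigma)$ by $\Xi-\sigma$ we find
\be\label{e:divided}
c(\Xi)\bn=c(\sigma)\bn+\Big(c_1+\sum_{m\ge2}c_m\sum_{l=0}^{m-1}\sigma^l\,\Xi^{m-1-l}\Big)\bd.
\eq
Since $\bn\cdot\bd=0$, the first inequality in~\eqref{e:rho} yields~\eqref{e:diss}.

The first bound in~\eqref{e:N} follows by integration, because $N=0$ at $t=0$. For $t\ge1$,~\eqref{e:dec1} and~\eqref{e:rep} give $\|z(t)\|_{\cX_x}\le C\sum_jN_j(t,x)+C\cE(t,x)$. Hence $\int_{t-1}^t\|z(s)\|_{L^1}ds\le CE[z]$ for $t\ge2$. By~\eqref{e:basic}, $\|z(t)\|_{L^1}$ is at most a constant times this integral if $t\ge2$, and at most $C\|z(0)\|_{L^1}$ if $t\le2$.
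\end{proof}

\subsection{Interaction estimates}
We apply the above construction both to $z$ and to $p$, and we mark with a tilde the objects associated with $p$. We let $\Xi_1:=\Xi\otimes I$ and $\Xi_2:=I\otimes\Xi$ act on $\ell^2\otimes\ell^2$, and we set $\omega:=e^{-\gamma|x-x'|}$.

\begin{proposition}\label{p:int}
If $\delta$ is small enough, then for every $j$ and every $i\ne j$
\begin{align}
\iiint\omega\,\tilde N_i(t,x)N_j(t,x')\,dxdx'dt&\le CE[p]E[z],\label{e:trans}\\
\iiint\omega\,\big|(\Xi_2-\Xi_1)\big(\tilde\bv^j(t,x)\otimes\bv^j(t,x')\big)\big|\,dxdx'dt&\le CE[p]E[z].\label{e:same}
\end{align}
\end{proposition}
\begin{proof}
We set $\mathfrak g:=E[p]E[z]$ and
\[
\cG(t,x,x'):=\sum_l\big[\tilde\cE(x)N_l(x')+\tilde N_l(x)\cE(x')+\tilde\cE(x')N_l(x)+\tilde N_l(x')\cE(x)\big].
\]
By~\eqref{e:cE} and~\eqref{e:N}, $\iiint\cG\le C\mathfrak g$.

{\sc Step 1:} we prove~\eqref{e:trans}. Let $\varphi\ge0$ be bounded, with $\varphi'(y)=-\mathrm{sign}(\lambda_j-\lambda_i)e^{-\gamma|y|}$. By~\eqref{e:diss},
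\[
\frac d{dt}\iint\varphi(x'-x)\tilde N_i(x)N_j(x')\le\iint\varphi'(x'-x)\big[\lambda_j+\sigma_j(x')-\lambda_i-\tilde\sigma_i(x)\big]\tilde N_i(x)N_j(x')+C\iint\cG.
\]
Since $|\lambda_i-\lambda_j|\ge4\rho$, the first integrand on the right is at most $-2\rho\,\omega\tilde N_iN_j$. It remains to integrate in time.

{\sc Step 2:} we reduce~\eqref{e:same} to an estimate for antisymmetric tensors. We fix $j$ and let $\bW$ be either of
\[
\bW^-:=\tilde\bv(x)\otimes\bv(x')-\bv(x)\otimes\tilde\bv(x'),\qquad \bW^+:=(\Xi_2-\Xi_1)\big(\tilde\bv(x)\otimes\bv(x')+\bv(x)\otimes\tilde\bv(x')\big).
\]
The tensor in~\eqref{e:same} is $\frac12[\bW^++(\Xi_2-\Xi_1)\bW^-]$. So it suffices to prove
\be\label{e:goal}
\iiint\omega M\le C\mathfrak g,\qquad M:=|\bW|.
\eq
For both choices, $\bW+\bW^T=0$ when $x=x'$. Write $\partial_1:=\partial_x$ and $\partial_2:=\partial_{x'}$. The operators $\Xi_1$ and $\Xi_2$ commute, and $\bv$ and $\tilde\bv$ satisfy~\eqref{e:vt} and~\eqref{e:vx} with the same $c$. Hence
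\[
\partial_t\bW+\sum_{a=1,2}\partial_a\big[(\lambda_j+\Xi_a)\bW\big]=O(\cG),\qquad \partial_a\bW=c(\Xi_a)\bW+O(\cG),
\]
where $c$ is evaluated at $(t,x)$ for $a=1$ and at $(t,x')$ for $a=2$. For the rest of this proof we set
\[
\bn:=\bW/M,\qquad\sigma_a:=\bn\cdot\Xi_a\bn,\qquad\bd_a:=(\Xi_a-\sigma_a)\bn,\qquad\Theta:=\big(|\bd_1|+|\bd_2|+\delta\big)M+\cG.
\]
The computation in the proof of Lemma~\ref{l:diss}, carried out in each variable, gives
\be\label{e:M}
\partial_tM+\sum_a\partial_a\big[(\lambda_j+\sigma_a)M\big]\le-\frac1{2b_j}\big(|\bd_1|^2+|\bd_2|^2\big)M+C\cG.
\eq
Thus $\iiint(|\bd_1|^2+|\bd_2|^2)M\le C\mathfrak g$. By the Cauchy--Schwarz inequality,
\be\label{e:Theta}
\iiint\omega\Theta\le C\Big(\mathfrak g\iiint\omega M\Big)^{1/2}+\delta\iiint\omega M+C\mathfrak g.
\eq
By~\eqref{e:rho} and~\eqref{e:divided}, $\partial_a\bW=c^*(\sigma_a)\bW+O(\Theta)$. Euler's identity for homogeneous functions then shows that, for every smooth $\beta$ and $a,a'\in\{1,2\}$,
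\be\label{e:euler}
\partial_a\big[\beta(\sigma_{a'})M\big]=c^*(\sigma_a)\beta(\sigma_{a'})M+O(\Theta).
\eq

{\sc Step 3:} we estimate $M$ on a strip $\Sigma:=\{|x-x'|<\varrho\}$, with $\varrho\le1$ to be chosen. The constants in this step do not depend on $\varrho$. Let $D:=|\bn+\bn^T|$. We have $DM=|\bW+\bW^T|$, which vanishes at $x'=x$, and $|\partial_2\bW|\le C(M+\cG)$. Integrating in $x'$ we get
\be\label{e:D}
\iiint_\Sigma DM\le C\varrho\iiint_\Sigma(M+\cG).
\eq
The entry $\bn_{00}$ satisfies $|\bn_{00}|\le D/2$. Since $\sigma_2=\bn^T\cdot\Xi_1\bn^T$, we also have $|\sigma_1-\sigma_2|\le2\rho D$. Every entry of $\bn$ other than $\bn_{00}$ appears in at least one of its two shifts, and so
\[
\rho^2(1-\bn_{00}^2)\le|\Xi_1\bn|^2+|\Xi_2\bn|^2=\sigma_1^2+\sigma_2^2+|\bd_1|^2+|\bd_2|^2.
\]
It follows that
\be\label{e:low}
M\le C\big(\sigma_1^2M+DM+\Theta\big).
\eq
On the other hand,~\eqref{e:euler} and~\eqref{e:rho} give
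\[
(\partial_1+\partial_2)[\sigma_1M]=\sigma_1\big(c^*(\sigma_1)+c^*(\sigma_2)\big)M+O(\Theta)\le-\frac1{b_j}\sigma_1^2M+C(DM+\Theta).
\]
The left-hand side has zero integral on $\Sigma$. Hence $\iiint_\Sigma\sigma_1^2M\le C\iiint_\Sigma(DM+\Theta)$. We combine this with~\eqref{e:D} and~\eqref{e:low}, and we fix $\varrho$ small enough to absorb the term $C\varrho\iiint_\Sigma M$. We obtain
\be\label{e:strip}
\iiint_\Sigma M\le C\iiint\omega\Theta.
\eq

{\sc Step 4:} we estimate $M$ outside $\Sigma$. Let $\varphi\ge0$ be a bounded function such that $\varphi'$ is continuous, is linear on $[-\varrho,\varrho]$, and equals $\mathrm{sign}(y)e^{-\gamma|y|}$ for $|y|\ge\varrho$. We evaluate $\varphi$ at $x'-x$ and use it as a test function in~\eqref{e:M}. This gives
\[
-C\mathfrak g\le\iiint\varphi'\,(\sigma_2-\sigma_1)M.
\]
By~\eqref{e:cstar} and~\eqref{e:rho}, the function $\beta(\sigma):=-\sigma/c^*(\sigma)$ is smooth and positive on $[-\rho,\rho]$. By~\eqref{e:euler}, $\sigma_aM=-\partial_a[\beta(\sigma_a)M]+O(\Theta)$. Integrating by parts we get
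\[
-\iiint\varphi''\,\big(\beta(\sigma_1)+\beta(\sigma_2)\big)M\le C\mathfrak g+C\iiint\omega\Theta.
\]
Now $\varphi''=-\gamma\omega$ outside $\Sigma$, and $\varphi''\le C$ on $\Sigma$. Using~\eqref{e:strip} we conclude that
\[
\iiint\omega M\le C\mathfrak g+C\iiint\omega\Theta.
\]
The left-hand side is finite. For small $\delta$, this inequality and~\eqref{e:Theta} imply~\eqref{e:goal}.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{t:tv}}\label{ss:end}
We fix $\delta$ so small that all the previous statements apply.

{\sc Step 1:} we show that, under~\eqref{e:boot},
\be\label{e:quad}
\cI[z]\le CE[p]E[z].
\eq
By~\eqref{e:basic}, the times $t\le1$ contribute at most $C\|p(0)\|_{L^1}\|z(0)\|_{L^1}$. For $t\ge1$,~\eqref{e:pq} and Proposition~\ref{p:dec} give
\[
\Psi[z]=p\otimes\cA z-\cA p\otimes z=\sum_{i,j}\Big[(\lambda_j-\lambda_i)\,\tilde y_0^i\otimes y_0^j+\tilde y_0^i\otimes(y_1^j+h_0^j)-(\tilde y_1^i+\tilde h_0^i)\otimes y_0^j\Big].
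\]
Fix $x$ and $x'$, and let $\|\cdot\|_{x,x'}$ be the norm of $L^1(\R^2)$ with the product of the weights of $\cX_x$ and $\cX_{x'}$. We expand the first factors by~\eqref{e:rep} at the point $x$, and the second factors at the point $x'$. Consider the products of the first sums in~\eqref{e:rep}. For $i\ne j$ they have norm at most $C\tilde N_i(x)N_j(x')$. For $i=j$ they add up to
\[
\sum_{m,m'\ge0}\big[\tilde v_m(x)v_{m'+1}(x')-\tilde v_{m+1}(x)v_{m'}(x')\big]\,R^m\phi\otimes R^{m'}\phi.
\]
The bracket is $\rho^{m+m'}$ times the entry $(m,m')$ of the tensor in~\eqref{e:same}. Since $K\rho\le1/2$, we deduce
\[
\begin{split}
\|\Psi[z](t)\|_{x,x'}\le{}&C\sum_{i\ne j}\tilde N_i(x)N_j(x')+C\sum_j\big|(\Xi_2-\Xi_1)(\tilde\bv^j(x)\otimes\bv^j(x'))\big|\\
&+C\tilde\cE(x)Z(x')+C\tilde Z(x)\cE(x'),
\end{split}
\]
where $Z(t,x):=\sum_j\big(N_j+\|y_0^j\|_{\cX_x}+\|y_1^j\|_{\cX_x}\big)$. By~\eqref{e:dec1} and~\eqref{e:N}, $\sup_t\int Z\,dx\le CE[z]$, and likewise for $\tilde Z$. By Fubini's theorem, $\tn\Psi\le C\iint\omega\|\Psi\|_{x,x'}dxdx'$. So~\eqref{e:quad} follows from Proposition~\ref{p:int} and~\eqref{e:cE}.

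{\sc Step 2:} we treat smooth data. With $z=p$, inequality~\eqref{e:quad} gives
\[
E[p]\le\TV u_0+CE[p]^2.
\]
The quantity $E[p]$ depends continuously on $t^*$ and equals $\TV u_0$ when $t^*=0$. If $\delta_0$ is small we infer $E[p]\le2\,\TV u_0$. By~\eqref{e:N}, $\TV u(t,\cdot)\le C\,\TV u_0$ as long as~\eqref{e:boot} holds. The limit of $u(t,\cdot)$ at $-\infty$ does not depend on $t$, so the left-hand side of~\eqref{e:boot} is at most $C\delta_0$. We take $C\delta_0\le\delta/2$. By continuation, the solution is global and satisfies~\eqref{e:boot} and~\eqref{e:tv} for all times. Also, $\|\partial_tu\|_{L^1}=\|\cA p\|_{L^1}\le C$.

For small $\delta_0$,~\eqref{e:quad} now gives $\cI[z]\le E[z]/2$ for every regular solution $z$. Therefore
\be\label{e:final}
E[z]\le2\|z(0)\|_{L^1},\qquad \|z(t)\|_{L^1}\le C\|z(0)\|_{L^1},
\eq
uniformly in $t^*$. Given two smooth data whose difference is integrable, we join them by a segment, along which~\eqref{e:u0} holds. The derivative of the solution with respect to the parameter of the segment is a regular solution of the linearized equation. Integrating~\eqref{e:final} along the segment we obtain~\eqref{e:l1}.

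{\sc Step 3:} we treat general data. Mollification preserves~\eqref{e:u0}. By~\eqref{e:l1}, the solutions with mollified data form a Cauchy family for the $L^1$ distance, uniformly in time. The limit solves~\eqref{e:nlc} and satisfies~\eqref{e:tv} and~\eqref{e:l1}.

Let now $u$ and $\tilde u$ be any two solutions with bounded $L^\infty$ norm and total variation on some time interval. Their difference $z$ solves
\[
\partial_tz+\partial_x(V(\tilde w)z)=-\partial_x(\bar H\,\eta\ast z),\qquad \bar H:=\int_0^1D_wF\big(u,\tilde w+\tau(w-\tilde w)\big)d\tau.
\]
Here $V(\tilde w)$ is Lipschitz continuous in $x$ and $\bar H$ has bounded variation. Arguing as in Lemma~\ref{l:comm} and restoring $\ee$, we get, for every $x_0\in\R$,
\be\label{e:speed}
\int_\R e^{-\gamma_0|x-x_0|/\ee}|u_\ee-\tilde u_\ee|(t,x)dx\le e^{C't/\ee}\int_\R e^{-\gamma_0|x-x_0|/\ee}|u_0-\tilde u_0|dx.
\eq
The constant $C'$ depends on the two solutions only through their bounds. This proves uniqueness. \qed

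\section{Proof of Theorem~\ref{t:conv}}\label{s:conv}
\subsection{Behavior along a line}
We first show that, along any line in the $(t,x)$ plane and for most times, a solution is close to a travelling wave with the speed of that line.

\begin{lemma}\label{l:line}
Let $u$ be a smooth global solution with $\ee=1$, as in {\sc Step 2} of \S\ref{ss:end}. Let $I\subseteq[1,+\infty[$ be an interval of length $L\ge1$. For every $a\in[1,L]$, $x_0\in\R$ and $|s|\le1+\max_j|\lambda_j|$ we have
\be\label{e:line}
\frac1L\int_I\int_{|x-x_0-st|\le a}|\partial_tu+s\,\partial_xu|\,dxdt\le C\Big(\frac aL+\frac1{\sqrt L}\Big)^{1/2}.
\eq
\end{lemma}
\begin{proof}
We use \S\ref{ss:diss} with $z=p$, for which $E[p]\le C$ by~\eqref{e:final}. In this proof, double integrals are over $I\times\R$. Fix a smooth non-decreasing $\psi$ such that $\psi'$ is compactly supported and $\psi'\ge1$ on $[-1,1]$. We evaluate $\psi$ and $\psi'$ at $(x-x_0-st)/a$.

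Fix $j$. By~\eqref{e:diss} and~\eqref{e:N}, the function $\partial_tN+\partial_x[(\lambda_j+\sigma)N]$ has $L^1$ norm at most $C$. Testing it with $a\psi$ we get
\be\label{e:m1}
\Big|\iint\psi'\,(\lambda_j+\sigma-s)N\Big|\le Ca.
\eq
The function $\bar\bv:=(\Xi+2\rho)\bv$ also satisfies~\eqref{e:vt} and~\eqref{e:vx}. So~\eqref{e:m1} holds for the corresponding $\bar N$ and $\bar\sigma$ as well. Since $\bar\bv=(\sigma+2\rho)\bv+N\bd$ and $\sigma+2\rho>0$, homogeneity and Lipschitz continuity give
\[
(\lambda_j+\bar\sigma-s)\bar N=(\sigma+2\rho)(\lambda_j+\sigma-s)N+O(N|\bd|).
\]
By~\eqref{e:N}, $\iint N|\bd|\le C\sqrt L$. A linear combination of the two versions of~\eqref{e:m1} thus yields
\[
\iint\psi'\,(\lambda_j+\sigma-s)^2N\le C(a+\sqrt L).
\]
For $t\ge1$ we have $\partial_tu+s\,\partial_xu=-\sum_j[(\lambda_j-s)y_0^j+y_1^j+h_0^j]$. Hence, by~\eqref{e:rep},
\[
\|\partial_tu+s\,\partial_xu\|_{\cX_x}\le C\sum_j\big|(\Xi+\lambda_j-s)\bv^j\big|+C\cE\le C\sum_j\big(|\lambda_j+\sigma_j-s|+|\bd_j|\big)N_j+C\cE.
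\]
We multiply by $\psi'$, integrate, and use the Cauchy--Schwarz inequality with $\iint N_j\le CL$. This gives~\eqref{e:line}.
\end{proof}

\subsection{Admissibility of the limit}
Assume first that $u_0-u^*\in L^1(\R)$. By~\eqref{e:l1}, we may replace $u_0$ by its mollification at scale $\ee$, so that $u_\ee$ is smooth. By Theorem~\ref{t:tv} and Helly's theorem, every sequence $\ee\to0^+$ has a subsequence along which $u_\ee(t,\cdot)$ converges in $L^1_{\mathrm{loc}}(\R)$, locally uniformly in $t$. The limit $u$ satisfies $u-u^*\in C^0(\R_+,L^1(\R))$ and $\TV u(t,\cdot)\le C_0\delta_0$. It is a distributional solution of~\eqref{e:cl}, because
\be\label{e:moll}
\|\eta_\ee\ast u_\ee(t,\cdot)-\hat\eta(0)u_\ee(t,\cdot)\|_{L^1}\le C\ee.
\eq
By Theorem~\ref{t:known}, we are left to verify Liu's condition. Let $(\bar t,\bar x)$ be a point of approximate jump, with profile $U$ as in~\eqref{e:U} and with $u^+$ on the $j$-th Hugoniot curve through $u^-$. We parametrize this curve by $\tau=\ell_j(u^\sharp-u^-)$, and we call $\tau^+$ the parameter of $u^+$. Fix a state $u^\sharp$ with $\tau$ strictly between $0$ and $\tau^+$. Since $u^\sharp-u^-$ and $u^+-u^-$ are eigenvectors of averages of $Df$,
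\be\label{e:hug}
u^\sharp-u^-=\tau\big(r_j+O(\delta_0)\big),\qquad s=\lambda_j+O(\delta_0).
\eq
We must show that $s\le s^\sharp$.

{\sc Step 1:} we extract approximate travelling waves. Choose radii $\varrho_k\to0$ and then $\ee_k$ in the convergent subsequence, and set
\[
u^k(t,x):=u_{\ee_k}(\bar t+\ee_kt,\bar x+\ee_kx),\qquad L_k:=\varrho_k/\ee_k.
\]
Each $u^k$ is a translate of a smooth solution with $\ee=1$. If $\ee_k$ is small enough, then $L_k\to+\infty$ and
\[
\alpha_k:=L_k^{-2}\int_0^{L_k}\int_{|x-st|\le L_k}|u^k-U|\,dxdt\to0.
\]
Let $a_k:=L_k\sqrt{\alpha_k}+\sqrt{L_k}$. Then $a_k\to+\infty$, $a_k/L_k\to0$ and $\alpha_kL_k/a_k\to0$. Define
\[
\mathcal F^k:=F(u^k,\eta\ast u^k)-su^k,\qquad\text{so that}\qquad\partial_x\mathcal F^k=-(\partial_tu^k+s\,\partial_xu^k).
\]
By Lemma~\ref{l:line} and Chebyshev's inequality, we can find $t_k\in[0,L_k]$ such that, after freezing $t=t_k$ and moving the point $st_k$ to the origin,
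\be\label{e:tw}
\int_{-a_k}^{a_k}|\partial_x\mathcal F^k|dx\to0,\qquad \frac1{a_k}\int_{-a_k}^{a_k}|u^k-U(0,\cdot)|dx\to0.
\eq
By the second limit and~\eqref{e:moll}, the mean value of $\mathcal F^k$ on $[-a_k,0]$ tends to $f(u^-)-su^-$. The first limit then gives
\be\label{e:flux}
\sup_{[-a_k,a_k]}\big|\mathcal F^k-f(u^-)+su^-\big|\to0.
\eq

{\sc Step 2:} we look at a point where $u^k$ crosses the level of $u^\sharp$. This is a nonlocal version of the sign argument used for viscous profiles in~\cite{MP}. Let $z^k:=u^k-u^\sharp$. By~\eqref{e:tw}, the smooth function $x\mapsto\mu_x(z^k)$ is close to $-\tau$ somewhere in $[-a_k/2,0]$, and close to $\tau^+-\tau$ somewhere in $[0,a_k/2]$. So for large $k$ there is a point $x_k$ with
\be\label{e:cross}
|x_k|\le a_k/2,\qquad \mu_{x_k}(z^k)=0,\qquad \tau\,\mu'_{x_k}(z^k)\ge0.
\eq
Let $\bar\cA_k$ be the average of the operators $\cA$ along the segment that joins the constant function $u^\sharp$ to $u^k$. Then $(\bar\cA_k-s)z^k=\mathcal F^k-f(u^\sharp)+su^\sharp$. These functions are uniformly bounded. Hence~\eqref{e:flux} and the Rankine--Hugoniot relation for $u^\sharp$ give
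\[
\big\|(\bar\cA_k-s)z^k-(s-s^\sharp)(u^\sharp-u^-)\big\|_{\cX_{x_k}}\to0.
\]
We apply Lemma~\ref{l:inv} at $x_k$ with $\cA':=\bar\cA_k-s+\lambda_j$, for which $\alpha=O(\delta_0)$. By~\eqref{e:inv},~\eqref{e:cstar},~\eqref{e:hug} and~\eqref{e:cross},
\[
0\le\tau\,\mu'_{x_k}(z^k)=\tau\,\mu'_{x_k}\big(R(\bar\cA_k-s)z^k\big)=\tau^2(s-s^\sharp)\Big(-\frac1{b_j}+O(\delta_0)\Big)+o(1).
\]
If $\delta_0$ is small, we let $k\to+\infty$ and obtain $s\le s^\sharp$. So $u$ is the vanishing viscosity solution, and the whole family converges.

{\sc Step 3:} we remove the assumption $u_0-u^*\in L^1(\R)$. Let $\tilde u_0$ be equal to $u_0$ on $[-r,r]$ and to $u^*$ elsewhere. It satisfies~\eqref{e:u0} with $3\delta_0$ in place of $\delta_0$, so after reducing $\delta_0$ the previous steps apply to it. Fix a compact set in the $(t,x)$ plane and take $r$ large. By~\eqref{e:speed}, $u_\ee-\tilde u_\ee$ tends to zero on this set in the $L^1$ norm in $x$, uniformly in $t$. By Theorem~\ref{t:known}, the two vanishing viscosity solutions agree there. \qed

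\section{Proof of Theorem~\ref{t:app}}\label{s:app}
We first justify the claim made after~\eqref{e:ker}. Let $\eta$ have unit mass, satisfy~\eqref{e:eta}, be supported in $\R_-$ and be non-decreasing there. Then
\[
-\mathrm{Re}\big(i\xi\hat\eta(\xi)\big)=\int_{-\infty}^0(1-\cos\xi x)\,\eta'(x)dx.
\]
The right-hand side is continuous and positive for $\xi\ne0$. It is comparable to $\xi^2$ near the origin and tends to $\eta(0^-)>0$ at infinity. Hence~\eqref{e:ker} holds.

To prove the theorem we verify~\eqref{e:hyp},~\eqref{e:stab} and~\eqref{e:nd} in the two cases.

{\sc Step 1:} we consider~\eqref{e:mc}. Here $d=1$, the matrix kernel is $\eta\,(1,\dots,1)$, and $g=0$. Let $a\in\R^n$ have the components $a_i:=(-u_i^*V_i'(w^*))^{1/2}>0$. After conjugation by $\mathrm{diag}(a_1,\dots,a_n)$, the symbol becomes
\[
A(\xi)=V(w^*)-\hat\eta(\xi)\,aa^T.
\]
Let $\zeta\in\mathbb C$ and let $e$ be an eigenvector of $V(w^*)-\zeta aa^T$. Then $a^Te\ne0$. Otherwise $e$ would be an eigenvector of $V(w^*)$, hence a multiple of a coordinate vector, and no coordinate vector is orthogonal to $a$. In particular, the eigenspaces of the symmetric matrix $A(0)$ are one-dimensional, which gives~\eqref{e:hyp}. If $A(0)e=V_i(w^*)e$, the $i$-th row gives $a^Te=0$ and so $e=0$. This proves~\eqref{e:nd}.

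By compactness, there is $c>0$ such that $|a^Te|\ge c$ for all such eigenvectors of unit Euclidean norm and all $|\zeta|\le\|\eta\|_{L^1}$. Let $\xi\ne0$, and let $e$ be a unit eigenvector of $-i\xi A(\xi)$ with eigenvalue $\mu$. Taking the Hermitian product with $e$ we find
\[
\mathrm{Re}\,\mu=\mathrm{Re}\big(i\xi\hat\eta(\xi)\big)|a^Te|^2\le-c^2\theta'\frac{\xi^2}{1+\xi^2},
\]
which is~\eqref{e:stab}.

{\sc Step 2:} we consider~\eqref{e:any}. Here $d=n$, the matrix kernel is $\eta I$, $V\equiv\Lambda I$ and $g(w)=f(w)-\Lambda w$. The limit flux is $f$, and~\eqref{e:nd} holds because $\Lambda>\lambda_n$. The eigenvalues of $-i\xi A(\xi)$ are $-i\xi\Lambda+(\Lambda-\lambda_j)\,i\xi\hat\eta(\xi)$, so~\eqref{e:stab} follows from~\eqref{e:ker}. \qed

\section{Proof of Theorem~\ref{t:nec}}\label{s:nec}
Take $\ee=1$ and $z_0\in C_c^\infty(\R;\R^n)$. For small $a>0$, let $u^a$ be the solution with datum $u^*+a\int_{-\infty}^xz_0$, and set $z^a:=\partial_xu^a/a$. By~\eqref{e:tv}, $\|z^a(t)\|_{L^1}\le C_0\|z_0\|_{L^1}$ and $\|u^a-u^*\|_{L^\infty}=O(a)$. The Fourier transform of $\cP z^a=0$ therefore gives, for fixed $\xi$,
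\[
\partial_t\hat z^a+i\xi A(\xi)\hat z^a=O(a).
\]
Letting $a\to0^+$ we get $|e^{-i\xi tA(\xi)}\hat z_0(\xi)|\le C_0\|z_0\|_{L^1}$. We now let $z_0$ concentrate to a Dirac mass times a coordinate vector. This yields $|e^{-i\xi tA(\xi)}|\le C_0$ for every $t\ge0$, so no eigenvalue of $-i\xi A(\xi)$ has positive real part. \qed

\end{document}
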